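\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate,hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\codim}{codim}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The exact gonality of dynatomic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Doyle and Poonen showed that the gonalities of the dynatomic curves of $z^d+c$ tend to infinity. We compute all of these gonalities in characteristic~$0$, for every $d\ge2$, every period, and every preperiod. For period $n\ge 3$, a function of least degree is the slope of the secant to the graph of $z^d+c$ through two suitable points of the cycle. We also compute the gonality of the quotient curve $X_0(n)$ when $d\ge5$.
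\end{abstract}

\maketitle

\section{Introduction}

\subsection{Dynatomic curves}

Let $d\ge2$, and let $k$ be a field of characteristic~$0$ containing the group $\mu_d$ of all $d$th roots of unity. Put $f(z)=z^d+c$ and
\[
\Phi_n(z,c)=\prod_{e\mid n}(f^e(z)-z)^{\mu(n/e)}.
\]
We write $X_1(n)$ for the smooth projective model of the curve $\Phi_n=0$, and $X_0(n)$ for its quotient by the automorphism $\sigma\colon(z,c)\mapsto(f(z),c)$. For $m\ge1$ and $\zeta\in\mu_d-\{1\}$, we write $X_1(m,n)^\zeta$ for the smooth projective model of $\Phi_n(\zeta^{-1}f^{m-1}(z),c)=0$. At its generic point, $z$ has preperiod $m$ and eventual period $n$. The curves $X_1(n)$ and $X_1(m,n)^\zeta$ are the \emph{dynatomic curves}. They are geometrically irreducible by \cite{Bousch,LS,Morton,Gao}; see \cite[Theorem~2.1]{DP}.

\subsection{Gonality}

The \emph{gonality} $\gamma(X)$ of a curve $X$ over $k$ is the least degree of a nonconstant function in $k(X)$. Doyle and Poonen \cite[Theorem~1.1]{DP} proved that the gonalities of the dynatomic curves tend to infinity. For $X_0(n)$, and hence for $X_1(n)$, they obtained a lower bound linear in $n$ \cite[Theorem~1.4]{DP}, whereas the evident upper bounds are exponential. Ji and Xie \cite{JX} have extended the qualitative statement to every non-isotrivial one-parameter family of complex rational maps. For $d=2$, the dynamical modular curves with infinitely many quadratic or cubic points are classified in \cite{DK,DG}.

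Our main result gives the gonality of every dynatomic curve. For $n\ge3$, let $r$ be the largest proper divisor of $n$, and set
\[
\Gamma_n=\frac{d-1}{d^2}\Bigl(\sum_{e\mid n}\mu(n/e)d^e+(d-1)\sum_{e\mid r}\mu(n/e)d^e\Bigr).
\]

\begin{theorem}\label{T:main}
Let $d\ge2$, and let $k\supset\mu_d$ have characteristic~$0$.
\begin{enumerate}[\upshape (a)]
\item For every $n\ge3$ we have $\gamma(X_1(n))=\Gamma_n$. A function of this degree is
\[
\frac{f^{r+1}(z)-f(z)}{f^r(z)-z}.
\]
Also $\gamma(X_1(1))=1$ and $\gamma(X_1(2))=\max(1,d-2)$.
\item For all $m,n\ge1$ and $\zeta\in\mu_d-\{1\}$ we have
\[
\gamma(X_1(m,n)^\zeta)=d^{m-1}\gamma(X_1(n)),
\]
unless $m\ge2$ and either $n=1$ or $n=d=2$. In those cases the gonality is $(d-1)d^{m-2}$.
\end{enumerate}
\end{theorem}

\begin{remark}
We have $\Gamma_n=(d-1)d^{n-2}+O(d^{n/2})$, and $\Gamma_n=(d-1)(d^{n-2}-d^{r-1})$ if $n$ is a prime power. For $d=2$ and $n=3,\dots,12$, the gonalities of $X_1(n)$ are
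\[
1,\ 2,\ 7,\ 12,\ 31,\ 56,\ 124,\ 240,\ 511,\ 990.
\]
\end{remark}

\begin{remark}
The theorem of Doyle and Poonen holds also in characteristic $p\nmid d$, and we do not improve it there. Our formula cannot hold in that generality. Indeed, suppose that $k$ is perfect and $p\mid d-1$. The substitution $z=cu$ turns $f$ into $c^{d-1}u^d+1$, and $u$ is separable over $k(c^{d-1})$. So the function in Theorem~\ref{T:main}(a), which is a polynomial in $u$ and $c^{d-1}$, is a $p$th power.
\end{remark}

A \emph{word} is an element $s=(s_i)$ of $\mu_d^{\Z/n\Z}$. It is \emph{primitive} if its least period is $n$.

\begin{theorem}\label{T:X0}
For $d\ge2$ and $n\ge3$,
\[
\frac{\Gamma_n}{n}\le\gamma(X_0(n))\le\frac1{dn}\,\#\Bigl\{\text{primitive words $s$ with }\sum_i s_i\ne0\Bigr\}.
\]
If $d\ge5$, the second inequality is an equality.
\end{theorem}

For $d\le4$ this determines $\gamma(X_0(n))$ only up to a factor of $d/(d-1)+o(1)$.

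We now describe the proof of Theorem~\ref{T:main}. With the points of the cycle as coordinates, $X_1(n)$ is one component of a nodal complete intersection in $\PP^n$ (Section~\ref{S:model}). Lazarsfeld \cite[Exercise~4.12]{Laz} used Bogomolov's instability theorem to show that a \emph{smooth} complete intersection curve of type $(d,\dots,d)$ in $\PP^n$ has gonality at least $(d-1)d^{n-2}$. His method has been combined with information on Picard groups of surfaces to show that pencils of low degree are linear projections; see \cite{HS,HLU}. For $d\ge3$ we follow this strategy, keeping exact account of the other components. A second application of Bogomolov's theorem, inside the center of the projection, then identifies the center (Sections~\ref{S:surfaces} and~\ref{S:d3}).

For $d=2$ the hypothesis of Bogomolov's theorem fails in general. Instead we write a function of low degree as a rational function of $z$ over $k(c)$, and locate its zeros using the symbolic dynamics at $c=\infty$ that appears in \cite{Morton} and \cite[\S4]{DP}. It turns out that either one fiber consists almost entirely of points above $c=\infty$, or the function separates almost all neighboring pairs of such points. A twisted form of Lazarsfeld's argument handles the first case, and Castelnuovo's method of bounding the genus handles the second (Section~\ref{S:d2}). Part~(b) is deduced in Section~\ref{S:towers}.

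\subsection{Preperiodic points of low degree}

The uniform boundedness theorem over function fields \cite[Theorem~1.7]{DP} rests on a bound for the period and preperiod in terms of the degree of the field. In characteristic~$0$ we obtain the optimal such bound.

\begin{corollary}\label{C:degree}
Let $m\ge0$ and $n\ge1$. Let $\gamma$ be the gonality of $X_1(m,n)^\zeta$, or of $X_1(n)$ if $m=0$, as given by Theorem~\ref{T:main}. Consider pairs $(z_0,c_0)$ such that $z_0$ has preperiod $m$ and eventual period $n$ under $z^d+c_0$.
\begin{enumerate}[\upshape (a)]
\item The least degree of an extension of the rational function field $k(u)$ containing such a pair with $c_0$ transcendental over $k$ is exactly $\gamma$.
\item Only finitely many such pairs of algebraic numbers satisfy $[\Q(z_0,c_0):\Q]<\gamma/2$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (a), $k(z_0,c_0)$ is the function field of the dynatomic curve, and gonality does not decrease in finite covers \cite[Proposition~A.1]{Poonen}. Conversely, we may take $u$ to be a function of degree $\gamma$. Part (b) follows from Frey's theorem \cite[Proposition~2]{Frey}: a curve over a number field with infinitely many points of degree at most $D$ has gonality at most $2D$.
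\end{proof}

Gonality does not increase under extension of the ground field, and it is unchanged under extension of an algebraically closed field \cite[Proposition~A.1]{Poonen}. The functions giving our upper bounds are all defined over $\Q(\mu_d)$. So from now on we take $k=\C$.

\section{A projective model of the periodic curves}\label{S:model}

Give $\PP^n$ the coordinates $w$ and $z_i$ for $i\in\Z/n\Z$. Put $q_i=z_i^d-w^{d-1}z_{i+1}$. Let $V$ be the $(n-1)$-dimensional space spanned by the forms $q_i-q_j$, and let $C\subset\PP^n$ be the scheme that it defines. The points of $C$ with $w=0$ will be called \emph{cusps}.

\begin{lemma}\label{L:model}\hfill
\begin{enumerate}[\upshape (a)]
\item The scheme $C$ is a reduced complete intersection curve, transverse to the hyperplane $w=0$. Its cusps are the words modulo scalars.
\item The components of $C$ are smooth curves $X_m\simeq X_1(m)$, one for each $m\mid n$. The cusps of $X_m$ are the words of least period $m$, so $X_m$ has degree $N_m=\frac1d\sum_{e\mid m}\mu(m/e)d^e$. If $m\ge3$, then $X_m$ spans the linear space $\{z_{i+m}=z_i\text{ for all }i\}$.
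\item The singularities of $C$ are nodes. For $m<m'$, the curves $X_m$ and $X_{m'}$ are disjoint unless $m\mid m'$, in which case they meet in $(d-1)m\varphi(m'/m)N_m$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
The equations $z_0^d=\dots=z_{n-1}^d$ define $d^{n-1}$ reduced points, which gives (a). On the chart $w=1$, setting $z=z_0$ and $c=-q_0$ identifies $C$ with the plane curve $f^n(z)=z$, with $z_i=f^i(z)$. Its components $\Phi_m=0$ are smooth and irreducible \cite[Theorems~1.1 and~1.2]{GO}. The intersection of $C$ with $\{z_{i+m}=z_i\}$ is the analogue of $C$ for period $m$, so the description of the cusps follows by induction. A nonzero linear combination of $1,z_0,\dots,z_{m-1}$ is a nonzero polynomial of $z$-degree at most $d^{m-1}$, and $d^{m-1}<\deg_z\Phi_m$ if $m\ge3$. This proves (b).

A point of exact period $m$ and multiplier $\lambda$ is a root of $\Phi_{m'}$ with $m'\ne m$ if and only if $\lambda$ is a root of unity of order $m'/m$ \cite[Theorem~4.5]{Sil}. At such a point, $c$ is unramified on $X_m$ because $\lambda\ne1$, and it is ramified on $X_{m'}$ because $\sigma^m$ fixes the point. So the two branches are transverse. Near the point, the restriction of $\partial_z(f^{m'}(z)-z)$ to $X_m$ equals $\lambda^{m'/m}-1$, and it also equals a unit times $\Phi_{m'}$. Hence the function $\lambda=d^m(z_0\cdots z_{m-1})^{d-1}$ on $X_m$ is unramified there. Its degree is $(d-1)mN_m$, and (c) follows.
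\end{proof}

Until Section~\ref{S:towers}, assume that $n\ge3$. Write $X=X_n$ and $N=N_n$, and let $g$ be the genus of $X$. Define three more quantities:
\begin{itemize}
\item $N'=d^{n-1}-N$ is the number of cusps not on $X$;
\item $\eta$ is the number of cusps not on $X$ that have $s_0\ne s_r$;
\item $\delta$ is the number of nodes of $C$ lying on $X$.
\end{itemize}
Lemma~\ref{L:model} and adjunction give
\begin{equation}\label{E:genus}
\delta=(d-1)\sum_{m\mid n,\ m<n}m\varphi(n/m)N_m,\qquad 2g-2=\bigl((n-1)(d-1)-2\bigr)N-\delta.
\end{equation}
If $n$ is a prime power, then $\eta=0$. Otherwise let $r'$ be the largest proper divisor of $n$ not dividing $r$. Then $r'<r$ and $r'\le n/3$, and $\eta\le\sum_{m=2}^{r'}(d-1)d^{m-2}<d^{r'-1}$. In all cases,
\begin{equation}\label{E:estimates}
d\eta\le d^{r-1}\le N'<\frac{d^r}{d-1},\qquad
\#\{\text{nodes of }C\}=(d-1)\sum_{m\mid n}(n-m)N_m<(n-1)d^r.
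\end{equation}
An imprimitive word satisfies $\sum_j s_je^{2\pi ij/n}=0$. Therefore
\begin{equation}\label{E:adjacent}
\text{two imprimitive words never differ in exactly one position.}
\end{equation}
Applied to words of length $r\ge2$, this gives $N_r\ge(d-1)d^{r-2}$.

\begin{proposition}\label{P:upper}
If $i\ne j$ in $\Z/n\Z$ and $r\mid j-i$, then $(z_{i+1}-z_{j+1})/(z_i-z_j)$ has degree $\Gamma_n$ on $X$, and exactly $\eta$ of the cusps not on $X$ have $s_i\neq s_j$. Moreover,
\begin{equation}\label{E:Gamma}
\Gamma_n=(d-1)(d^{n-2}-N'+\eta)\le\frac{d-1}{d}N.
\end{equation}
\end{proposition}

\begin{proof}
On $w=1$ the function equals $(z_i^d-z_j^d)/(z_i-z_j)$. So it has a pole of order $d-1$ at each cusp with $s_i=s_j$, and no other pole. For $e\mid n$, the number of words of period dividing $e$ with $s_i=s_j$ is $d^e$ if $e\mid r$, and $d^{e-1}$ otherwise. M\"obius inversion gives the degree $\Gamma_n$, and shows that the count does not depend on $(i,j)$. Since $d^{n-2}$ cusps of $C$ have $s_0=s_r$, we get the equality in \eqref{E:Gamma}. The inequality follows from $d\eta\le N'$.
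\end{proof}

One pencil in period $6$ will need separate treatment. For $n=6$ we have
\begin{equation}\label{E:six}
N'=d^2+d-1,\quad \eta=d-1,\quad\delta=(d-1)(3d^2+4d-5),\quad\Gamma_6=(d-1)(d^4-d^2).
\end{equation}

\begin{lemma}\label{L:six}
Let $n=6$. If $P$ and $Q$ are independent linear forms vanishing on $X_2\cup X_3$, then $P/Q$ has degree at least $\Gamma_6$ on $X$.
\end{lemma}

\begin{proof}
The space $\Lambda=\{P=Q=0\}$ must be the span of $X_2\cup X_3$. It is the $\PP^4$ parametrized by $z_i=u_i+(-1)^iv$, where $u_{i+3}=u_i$. The degree of $P/Q$ is $N-\length(X\cap\Lambda)$. On $\Lambda$ we have $q_i-q_{i+3}=\pm vG_i$, where
\[
G_i=\frac{(u_i+v)^d-(u_i-v)^d}{v}+2w^{d-1}.
\]
The curve $\Theta=\{G_0=G_1=G_2=0\}\subset\Lambda$ is finite and generically \'etale of degree $(d-1)^3$ over the $(v:w)$-line. It contains $X_2$ and no other component of $C$. The ideal sheaf $\mathcal J$ of $X_2$ in $\Theta$ is torsion-free of rank $1$ on the remaining components of $\Theta$, whose total degree is $(d-1)^3-(d-1)$. So for general $q\in V$, the sheaf $\mathcal J/q\mathcal J$ has length $d^2(d-1)(d-2)$.

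Filter $\OO=\OO_{X\cap\Lambda}$ by $\OO\supset v\OO\supset v\mathcal I_{X_2}\OO$. The first quotient is $\OO_{X\cap(X_1\cup X_3)}$. The second is a quotient of $\OO_{X\cap X_2}$. The last term is a quotient of $\mathcal J/q\mathcal J$. Hence $\length(X\cap\Lambda)\le\delta+d^2(d-1)(d-2)$. By \eqref{E:six}, the degree of $P/Q$ is at least $\Gamma_6+(d-1)(d-2)^2$.
\end{proof}

\section{Generic surfaces}\label{S:surfaces}

Let $\Lambda\subseteq\PP^n$ be a linear subspace of dimension $t\ge3$. Let $K$ be the function field of the affine space $V^{t-2}$. The \emph{generic surface in $\Lambda$} is the scheme $S\subset\Lambda_K$ cut out by the generic $(t-2)$-tuple of elements of $V$. Let $H$ be its hyperplane class. Let $R$ be the sum of the curves $X_m\subset\Lambda$ with $m<n$, and put $T=dH-R$. In this section, sums over $m$ run over the components of $R$. If $\Lambda=\PP^n$, then $C\sim dH$ on $S$, so $T\sim X$ and $X^2=dN-\delta$.

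\begin{lemma}\label{L:Pic}
The scheme $S$ is a smooth surface over $K$, and $\Pic S$ is generated by $H$ and the components of $R$.
\end{lemma}

\begin{proof}
Let $B=C\cap\Lambda$. The pairs consisting of a point of $\Lambda-B$ and a tuple vanishing there form a vector bundle over $\Lambda-B$. The scheme $S-B$ is the generic fiber of its projection to $V^{t-2}$. So $S-B$ is smooth, and its Picard group is generated by $H$.

At a point of $B$, the differentials of the elements of $V$ span a space of dimension at least $t-2$, and at least $t-1$ if the point is not a node of $C$. The tuples with dependent differentials at the point thus have codimension at least $1$, respectively at least $2$. As $\dim B\le1$, the surface $S$ is smooth along $B$. So $\Pic S$ is generated by $H$ and the curves in $B$. Finally, $X\subset B$ only if $\Lambda=\PP^n$, and then $X\sim dH-R$.
\end{proof}

Comparing adjunction on $S$ and on $C$ gives
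\begin{equation}\label{E:selfint}
X_m^2=\bigl(d+(n-t)(d-1)\bigr)N_m-\#\{\text{nodes of $C$ on }X_m\}.
\end{equation}
Define $\lambda_m$ by $R\cdot X_m=-\lambda_mN_m$. By Lemma~\ref{L:model}(c),
\[
\lambda_m\ge(d-1)\bigl(m\varphi(n/m)-(n-t)\bigr)-d\ge(d-1)\bigl(\varphi(n)-(n-t)\bigr)-d.
\]
We use $S$ only in the following three situations. In each of them $\lambda_m\ge\max(1,d-2)$.
\[
t=n,\ d\ge3;\qquad t=n-2,\ d\ge3,\ n\ge10;\qquad t=n,\ d=2,\ n\ge10.
\]

\begin{lemma}\label{L:lattice}
In these situations, let $D=eH-\sum a_mX_m$ with $e,a_m\in\Z$.
\begin{enumerate}[\upshape (a)]
\item If $D^2\ge0$ and $D\cdot H>0$, then $e>0$.
\item If $1\le e\le d/2$, then
\[
D\cdot(T-D)\ge(d-e)(eH^2-H\cdot R)+(d-2e)\sum_{a_m\le0}N_m+\sum_{m<m'}(a_m-a_{m'})^2X_m\cdot X_{m'}.
\]
\item Suppose that $e\le0$, or that $e=1$, $t=n$ and $(d,n)\ne(3,3),(3,4)$. Then every section of $\OO_S(D)$, viewed as a rational section of $\OO_S(eH)$, is a form of degree $e$. In particular, it is zero if $e<0$.
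\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
\Bigl(\sum a_mX_m\Bigr)^2=-\sum\lambda_mN_ma_m^2-\sum_{m<m'}(a_m-a_{m'})^2X_m\cdot X_{m'},
\]
so the $X_m$ span a negative definite lattice. The projection $H^*$ of $H$ to its orthogonal complement satisfies $H\cdot H^*=(H^*)^2>0$ and $D\cdot H^*=e(H^*)^2$. Now (a) follows from the Hodge index theorem. Expanding gives
\begin{multline*}
D\cdot(T-D)=(d-e)(eH^2-H\cdot R)+\sum N_m(a_m-1)\bigl(\lambda_ma_m-(d-2e)\bigr)\\
+\sum_{m<m'}(a_m-a_{m'})^2X_m\cdot X_{m'},
\end{multline*}
and (b) follows since $\lambda_m\ge d-2e\ge0$.

For (c), let a nonzero section have a pole of order $b_m\in\Z$ along $X_m$. Then $eH+\sum b_mX_m$ is equivalent to an effective divisor containing no component of $R$. Choose $m$ with $b_m$ maximal, and suppose that $b_m\ge1$. Intersecting with $X_m$ gives
\[
0\le(e-b_m\lambda_m)N_m-\sum_{m'\ne m}(b_m-b_{m'})X_m\cdot X_{m'}.
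\]
This forces $e=\lambda_m=1$, so $(d,n,m)=(3,6,1)$. It also forces $b_2=b_1$, so we could have chosen $m=2$, a contradiction. Thus the section is regular. It is a form because $S$ is a complete intersection.
\end{proof}

\begin{proposition}[Bogomolov]\label{P:Bog}
Let $F$ be a vector bundle of rank $2$ on $S$ with $c_1(F)=-A$ and $A^2>4c_2(F)$. Then there are a divisor $D$ and a map $\OO_S(-D)\to F$ with finite zero locus such that
\[
(A-2D)^2>0,\qquad(A-2D)\cdot H>0,\qquad c_2(F)\ge D\cdot(A-D).
\]
\end{proposition}

\begin{proof}
Over $\overline K$, see \cite[\S4]{Laz}. The subsheaf $\OO(-D)$ is the maximal destabilizing subsheaf for $H$. It is unique, so it descends to $K$.
\end{proof}

Our bundles will mostly come from Lazarsfeld's construction. Take $\Lambda=\PP^n$, and regard $H$ on $X$ as the sum of the cusps. Let $h\in\C(X)$ be nonconstant and let $j\in\{0,1\}$. Let $E$ be the least effective divisor such that the polar divisor of $h$ is at most $jH+E$. Then $(P,Q)\mapsto P-hw^jQ$ is a surjection $\OO_S(jH)\oplus\OO_S\to\OO_X(jH+E)$. Its kernel $F_j(h)$ is a vector bundle with
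\begin{equation}\label{E:Chern}
c_1(F_j(h))=-(X-jH),\qquad c_2(F_j(h))=\deg E.
\end{equation}
These bundles will produce linear forms $P,Q$ over $K$ that satisfy $P=hQ$ on $X$ and vanish on certain $X_m$. Such conditions are linear equations over $\C$, so we may then replace $P$ and $Q$ by forms over $\C$.

\section{Gonality for \texorpdfstring{$d\ge3$}{d at least 3}}\label{S:d3}

In this section $d\ge3$, and $S$ is the generic surface in $\PP^n$.

\begin{lemma}\label{L:linear}
Let $h\in\C(X)$ be nonconstant of degree $\gamma<\min(N,X^2/4)$. Then $h=P/Q$ for two sections $P,Q$, with no common component, of a divisor $D=H-\sum_{m<n}a_mX_m$ on $S$, and
\begin{equation}\label{E:lower}
\gamma\ge\Gamma_n-(d-1)\eta+(d-2)\sum_{a_m\le0}N_m+\sum_{m<m'<n}(a_m-a_{m'})^2X_m\cdot X_{m'}.
\end{equation}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{P:Bog} to $F_0(h)$. We get $D=eH-\sum a_mX_m$ and sections $P,Q$ of $\OO_S(D)$ with $P=hQ$ on $X$. They have finitely many common zeros outside $X$. They do not both vanish on $X$, since $(D-X)\cdot H<0$. So $D^2\ge0$, and $D\cdot H>0$ because $h$ is nonconstant. Lemma~\ref{L:lattice}(a), applied to $D$ and to $X-2D$, gives $1\le e<d/2$. If $e\ge2$, then $d\ge5$, and Lemma~\ref{L:lattice}(b) and \eqref{E:estimates} give
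\[
\gamma\ge2(d-2)(d^{n-2}-N'/2)=N+(d-4)d^{n-2}-(d-3)N'\ge N.
\]
So $e=1$, and \eqref{E:lower} follows from Lemma~\ref{L:lattice}(b) and \eqref{E:Gamma}.
\end{proof}

\begin{lemma}\label{L:center}
Suppose that $n\ge10$ is not a prime power. If $P$ and $Q$ are independent linear forms vanishing on $X_r$, then $P/Q$ has degree at least $\Gamma_n$ on $X$.
\end{lemma}

\begin{proof}
Suppose that the degree $\gamma$ is less than $\Gamma_n$. Let $\Lambda=\{P=Q=0\}$.

\emph{Case I: no nonzero element of $V$ vanishes on $\Lambda$.}
Let $S'$ be the generic surface in $\Lambda$, with its divisors $R$ and $T$. Complete its $n-4$ equations to a basis of $V\otimes K$ by forms $G_1,G_2,G_3$. These are linearly independent on $S'$. They generate the ideal of $C\cap\Lambda$ in $S'$, which is $\mathcal I_Z(-R)$ for a finite scheme $Z$. The kernel $F$ of $\OO_{S'}^3\to\mathcal I_Z(T)$ is a vector bundle with $c_1=-T$ and $c_2=T^2-\length Z$.

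Let $\theta$ be the number of nodes of $C$ with exactly one branch on $R$. By \eqref{E:selfint},
\[
T^2=d^{n-2}+(d-2)H\cdot R-\theta.
\]
The sheaf $\mathcal I_R/\mathcal I_{C\cap\Lambda}$ has the same length as $Z$, and it maps to $\OO_{X\cap\Lambda}$ with cokernel $\OO_{X\cap R}$. So $\length Z\ge N-\gamma-\theta$. Therefore
\begin{equation}\label{E:c2}
c_2(F)\le\gamma-(d-1)(d^{n-2}-N')<(d-1)\eta.
\end{equation}
Since $d^{n-2-r}\ge n+1$, the estimates \eqref{E:estimates} give $T^2>2d^r>4c_2(F)$. Proposition~\ref{P:Bog} yields a divisor $D=eH-\sum a_mX_m$ with $e<d/2$, together with a nontrivial relation among the $G_i$ whose coefficients are sections of $\OO(D)$. If $e\le0$, the coefficients are constants by Lemma~\ref{L:lattice}(c), which is impossible. If $e\ge1$, Lemma~\ref{L:lattice}(b) gives $c_2(F)\ge(d-1)(d^{n-4}-N')$. This contradicts \eqref{E:c2}, because $n-4\ge r+1$.

\emph{Case II: a nonzero element $\sum\alpha_iq_i$ of $V$ vanishes on $\Lambda$.}
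By Lemma~\ref{L:model}(b), $\Lambda$ contains the space $\{z_{i+r}=z_i\}$. In particular, $P$ and $Q$ do not involve $w$. Hence $\sum\alpha_iz_i^d$ and $\sum\alpha_iz_{i+1}$ both vanish on $\Lambda$. Let $I=\{i:\alpha_i\ne0\}$. Since $\sum\alpha_i=0$, we have $\#I\ge2$.

Suppose that $\#I\ge3$. Then $\sum\alpha_iz_i^d$ is irreducible, so the projection of the cone over $\Lambda$ to $\C^I$ has codimension at least $2$. Thus $P$ and $Q$ involve only the $z_i$ with $i\in I$. As $\sum\alpha_iz_{i+1}$ lies in their span, $I+1\subseteq I$, so $I=\Z/n\Z$. But a smooth hypersurface of degree $d$ in $\PP^{n-1}$ contains no linear space of dimension $n-3$ when $n\ge5$.

So $I=\{i,j\}$. Then $z_{i+1}-z_{j+1}$ and some $z_i-\zeta z_j$ with $\zeta\in\mu_d$ vanish on $\Lambda$, and they span the same space as $P$ and $Q$. Since they vanish on $\{z_{i+r}=z_i\}$, we have $\zeta=1$ and $r\mid j-i$. Now Proposition~\ref{P:upper} gives $\gamma=\Gamma_n$, a contradiction.
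\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(a) for $d\ge3$ and $n\ge3$]
We first check that
\[
X^2-4\Gamma_n=(d-2)^2d^{n-2}+(3d-4)N'-4(d-1)\eta-\delta
\]
is positive. For $n=3,4,6$ it equals, respectively,
\[
(d-2)^2d+d-2,\qquad(d-2)^2d^2+d(d-2),\qquad(d-2)^2d^4-6d^2+10d-5.
\]
For all other $n$ it exceeds $d^{n-2}-(n-1)d^r\ge0$, by \eqref{E:estimates}.

By Proposition~\ref{P:upper}, it suffices to rule out a nonconstant $h$ of degree less than $\Gamma_n$. Lemma~\ref{L:linear} applies to such an $h$. By \eqref{E:lower} we have $\eta>0$, so $n$ is not a prime power. Since $N_r\ge(d-1)d^{r-2}\ge(d-1)\eta$, we also have $a_r\ge1$. By Lemma~\ref{L:lattice}(c), $P$ and $Q$ are linear forms, and $a_m$ is the smaller of their orders of vanishing along $X_m$. If $n\ge10$, this contradicts Lemma~\ref{L:center}.

If $n=6$, then $a_1\ge1$ as well, since $X_1$ lies in the span of $X_3$. Lemma~\ref{L:six} then shows that $a_2=0$. Since $\eta=N_2=X_1\cdot X_2=d-1$, the right side of \eqref{E:lower} is at least $\Gamma_6$, a contradiction.
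\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:X0}]
The lower bound follows from Theorem~\ref{T:main}(a), whose case $d=2$ is proved in the next section. The upper bound is the degree of the nonconstant function $\sum z_i/w$ on $X_0(n)$.

Let $d\ge5$. Then $N>d^{n-1}-d^r\ge(n-1)d^r>\delta$, so $X^2>4N$. It suffices to show that a nonconstant $\sigma$-invariant function $h$ of degree less than $N$ on $X$ is a M\"obius transform of $\sum z_i/w$. By Lemmas~\ref{L:linear} and~\ref{L:lattice}(c), $h=P/Q$ for linear forms $P$ and $Q$. No quadric contains $X$, because the monomials of degree at most $2$ in $z_0,\dots,z_{n-1}$ have distinct $z$-degrees, all less than $\deg_z\Phi_n$. Hence $P\,\sigma^*Q=Q\,\sigma^*P$ identically. So $P$ and $Q$ lie in one eigenspace of $\sigma^*$. The only eigenspace of dimension greater than $1$ is spanned by $w$ and $\sum z_i$.
\end{proof}

\section{Gonality for \texorpdfstring{$d=2$}{d=2}}\label{S:d2}

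In this section $d=2$. Put $M=2N=\deg_z\Phi_n$ and $p=2^{n-2}-N'$, so that
\[
M=2^{n-1}+2p,\qquad\Gamma_n=p+\eta.
\]
An \emph{edge in direction $i$} is a pair of cusps of $X$ represented by words that differ only in position $i$. By \eqref{E:adjacent}, there are exactly $p$ edges in each direction.

We suppose throughout that $h\in\C(X)$ is nonconstant of degree $\gamma<\Gamma_n$, and we seek a contradiction. Call an edge \emph{flat} if $h$ takes the same value at its two cusps.

\subsection{Binary digit sums}

Let $\Sigma(m)$ be the total number of ones in the binary expansions of $0,\dots,m-1$, and let $\beta_j(m)=\sum_{i=0}^{m-1}\lfloor i/2^j\rfloor$. Then $\beta_j(m)$ is the minimum of $\sum\binom{m_i}2$ over all ways to write $m$ as a sum of $2^j$ integers $m_i$. Counting digits gives
\begin{gather*}
\Sigma(m)=\tbinom m2-\sum_{j\ge1}\beta_j(m),\qquad\Sigma(2m)=2\Sigma(m)+m,\qquad\Sigma(2^j)=j2^{j-1},\\
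\Sigma(2^j+m)=\Sigma(2^j)+\Sigma(m)+m,\qquad\Sigma(2^j-m)=\Sigma(2^j)+\Sigma(m)-jm\qquad(0\le m\le2^j).
\end{gather*}
We also need Graham's inequality \cite{Graham}: for $0\le a\le m$,
\begin{equation}\label{E:Graham}
\Delta(m,a):=\Sigma(m)-\Sigma(a)-\Sigma(m-a)\ge\min(a,m-a).
\end{equation}
If $a\le2p$, then $\Delta(M,a)=a+\Delta(2p,a)$. If moreover $a\ge2^{n-2}$, then $\Delta(2p,a)=2p-a+\Delta(2p-2^{n-2},a-2^{n-2})$. So \eqref{E:Graham} gives
\begin{align}
\Delta(M,a)&\ge\max\bigl(a,\min(2a,2p)\bigr)&&\text{if }0\le a\le N,\label{E:D1}\\
\Delta(M,a)&\ge2p+\min(2p-a,\,a-2^{n-2})&&\text{if }2^{n-2}\le a\le2p.\label{E:D2}
\end{align}
Define
\[
\epsilon=\Sigma(N)-(g-1+N),\qquad\xi=\gamma-p+\epsilon.
\]
Our assumption on $h$ says that $\xi<\eta+\epsilon$.

\begin{lemma}\label{L:numbers}
If $n$ is a prime power, then $\xi<0$. If $n=6$, then $\xi\le0$. If $n$ is not a prime power, then $6\xi<2p-2^{n-2}$, and if in addition $n\ge10$, then
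\[
44\xi<2^{n-2}-\delta\qquad\text{and}\qquad7\xi<2^{n-6}-b,
\]
where $b=N'$ for odd $n$ and $b=N'-3\cdot2^{r-3}$ for even $n$.
\end{lemma}

\begin{proof}
By \eqref{E:genus}, $2\epsilon=\delta-(n-1)N'+2\Sigma(N')$. Write $N'=2^{r-1}+N''$. Then $N''=0$ if $n$ is a prime power, and $N''<2^{r'}\le2^{r-1}$ otherwise. We have $m\varphi(n/m)\le n-r$ when $m\mid r$, so $\delta\le(n-r)2^{r-1}+(n-1)N''$. Hence $\epsilon\le N''+\Sigma(N'')$. This settles the case of prime powers, and otherwise gives $\xi<(r'+3)2^{r'-1}$.

For $n\ge18$, use $\xi<(n/3+3)2^{n/3-1}$, $N'<2^{n/2}$ and $\delta<n2^{n/2}$. These bounds imply the three inequalities at $n=18$, where they equal $288$, $512$ and $9216$. Their ratios to $2^n$ decrease with $n$. The remaining cases follow from this table.
\[
\begin{array}{c|ccccc}
n&6&10&12&14&15\\\hline
N'&5&17&38&65&19\\
\delta&15&87&236&459&194\\
\eta&1&1&4&1&2\\
\epsilon&0&0&2&0&1
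\end{array}\qedhere
\]
\end{proof}

\subsection{Rational interpolation}

Let $a_i$ be the least degree of a rational function $\mathcal R$ over $\C(c)$ with $h=\mathcal R(z_i)$. Since $\gamma<M$, we have $a_i\ge1$. The $2N+2$ functions $z_i^j$ and $hz_i^j$ with $0\le j\le N$ are linearly dependent over $\C(c)$, so $a_i\le N$. Composing with $f$ gives $a_{i-1}\le2a_i$. If this inequality is strict, then two distinct rational functions, of degrees $a_{i-1}$ and $2a_i$, agree at the $M$ roots of $\Phi_n$, so $a_{i-1}+2a_i\ge M$. Therefore
\begin{equation}\label{E:doubling}
a_{i-1}\le2a_i\ \text{ for all }i,\qquad\max_ia_i\ge M/3.
\end{equation}

\begin{proposition}\label{P:tree}
Fix $i$. Let $a=a_i$ and $\psi=2\xi+2p-\Delta(M,a)$.
\begin{enumerate}[\upshape (a)]
\item We have $\psi\ge0$.
\item There are at most $\frac12\bigl(\psi+\max(2p-a,0)\bigr)$ flat edges in direction $i-1$.
\item If $a\le2p$ and $M-2a\ge2^{n-2}$, then $h$ takes one and the same value at all but at most $a+2\psi$ cusps of $X$.
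\item If $a=2p$ and $\psi=0$, then $h$ is a ratio of linear forms vanishing on every $X_m$ with $m<n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Using $\sigma$, we may assume that $i=0$. Write $c=-t^{-2}$, and put $\|x\|=-\operatorname{ord}_t(x)$ on an algebraic closure of $\C((t))$. By Lemma~\ref{L:model}, for each word $s$ there is a root $x_s\in\C((t))$ of $f^n(z)-z$ with $f^j(x_s)=s_jt^{-1}+O(1)$ for all $j$. The roots of $\Phi_n$ are the $x_s$ with $s$ primitive. Since $f(x)-f(x')=(x-x')(x+x')$,
\begin{equation}\label{E:distance}
\|x_s-x_{s'}\|=1-j\quad\text{if $s$ and $s'$ first differ in position }j\in\{0,\dots,n-1\}.
\end{equation}
For real $\tau$, a \emph{disc of depth $\tau$} is a set $\{y:\|y-x_s\|\le1-\tau\}$ with $s$ primitive. Let $j(\tau)=\max(0,\lceil\tau\rceil)$. For $\tau\le n$, these discs correspond to the initial segments of length $j(\tau)$ of the primitive words.

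Write $h=P/Q$ with $P,Q\in\C[z,c]$ coprime and of $z$-degree at most $a$. Replace $P$ and $Q$ by two general $\C$-linear combinations of them. Then $h$ has no zero or pole at a cusp, and $P(x_s+z)$ and $Q(x_s+z)$ have the same Newton polygon for each $s$. So $P$ and $Q$ have degree $a$, their leading coefficients have the same value $L\ge0$ under $\|\cdot\|$, and each disc $B$ contains the same number $\nu(B)$ of roots of $P$ as of $Q$. Let $\rho(B)$ be the number of roots of $\Phi_n$ in $B$. Summing over the discs of depth $\tau$, put
\[
a(\tau)=\sum\nu(B),\qquad W(\tau)=\sum\nu(B)\bigl(\rho(B)-\nu(B)\bigr).
\]

(a) On the smooth affine curve $\Phi_n=0$, the function $P$ has $\gamma+\dim\C[z,c]/(P,Q,\Phi_n)$ zeros. Hence $\gamma\ge\deg_c\Res_z(\Phi_n,P)-\deg_c\Res_z(P,Q)$. In other words,
\begin{equation}\label{E:resultant}
2\gamma\ge(M-2a)L+\sum_{x,y}\|x-y\|-\sum_{y,y'}\|y-y'\|,
\end{equation}
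where $x$, $y$, $y'$ run over the roots of $\Phi_n$, $P$, $Q$. Into this we substitute the ultrametric bound
\begin{equation}\label{E:ultra}
\|y-y'\|\le\min_x\max(\|x-y\|,\|x-y'\|).
\end{equation}
For $\tau_0\ll0$, the right side of \eqref{E:ultra} is $1-\tau_0$ minus the measure of the set of $\tau\ge\tau_0$ for which $y$ and $y'$ lie in a common disc of depth $\tau$. The same description applies to $\|x-y\|$. So
\[
2\gamma\ge(M-2a)L+a(M-a)(1-\tau_0)-\int_{\tau_0}^\infty W(\tau)\,d\tau.
\]
For $\tau>n-1$ we have $\rho(B)=1$, so $W(\tau)\le0$. For $\tau\le n-1$ and $j=j(\tau)$, put
\[
W_j=\sum\tbinom{\rho(B)}2-\beta_j(a)-\beta_j(M-a).
\]
Since $\nu(\rho-\nu)=\binom\rho2-\binom\nu2-\binom{\rho-\nu}2$, we have $W(\tau)\le\sum\binom{\rho(B)}2-\beta_j(a(\tau))-\beta_j(M-a(\tau))$. As $a(\tau)\le a\le M/2$, this implies
\begin{equation}\label{E:slack}
W_j-W(\tau)\ge(a-a(\tau))\Bigl(\Bigl\lfloor\frac{M-a}{2^j}\Bigr\rfloor-\Bigl\lfloor\frac{a-1}{2^j}\Bigr\rfloor\Bigr)\ge0.
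\end{equation}
Now $W_0=a(M-a)$, and \eqref{E:distance} shows that
\[
W_0-\sum_{j=1}^{n-1}W_j=\sum_{\{x,x'\}}\|x-x'\|-\Sigma(a)-\Sigma(M-a).
\]
The sum over pairs of distinct roots of $\Phi_n$ is the $c$-degree of the discriminant of $\Phi_n$. By Riemann--Hurwitz it equals $2g-2+3N=\Sigma(M)-2\epsilon$. Altogether,
\begin{equation}\label{E:master}
\psi\ge(M-2a)L+\int_{-\infty}^{n-1}\bigl(W_{j(\tau)}-W(\tau)\bigr)\,d\tau\ge0.
\end{equation}

(b) Let $n-2<\tau<n-1$. There are $2p$ discs of depth $\tau$ with $\rho(B)=2$, two for each edge in direction $n-1$. Hence $W_{n-1}=2p-\max(2p-a,0)$. A disc contributes $1$ to $W(\tau)$ if $\rho(B)=2$ and $\nu(B)=1$, and at most $0$ otherwise.

Suppose that a disc belonging to a flat edge contributes $1$ for some such $\tau$. Let $x,x'$ be the roots of $\Phi_n$ in it, and let $y$ and $y'$ be the roots of $P$ and $Q$ in it. By uniqueness, $y$ and $y'$ lie in $\C((t))$. So $\|x-y\|=\|x-y'\|$ and $\|x'-y\|=\|x'-y'\|$ are integers, and hence are at most $2-n=\|x-x'\|$. Roots outside the disc contribute factors congruent to $1$ modulo $t$ to $h(x)/h(x')$. Flatness therefore says that
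\[
\frac{(x-y)(x'-y')}{(x-y')(x'-y)}-1=\frac{(x-x')(y-y')}{(x-y')(x'-y)}\equiv0\pmod t.
\]
Thus $\|y-y'\|\le\min(\|x-y\|,\|x'-y\|)-1$, which improves \eqref{E:ultra} by $1$ for this pair. The gain cancels the contribution of the disc to $\int_{n-2}^{n-1}W$. So if there are $\kappa$ flat edges, the proof of \eqref{E:master} gives $\psi\ge W_{n-1}-(2p-2\kappa)$, as required.

(c) Say that a root $y$ of $P$ is \emph{attached} to a root $x$ of $\Phi_n$ if no root of $\Phi_n$ is closer to $y$ than $x$ is. Suppose that no $y$ is attached to $x$. Then each root of $P$ lies in one of the open discs $\{y:\|y-x'\|<\|x-x'\|\}$, where $x'\ne x$ is a root of $\Phi_n$. Any two of these discs are equal or disjoint, and each contains equally many roots of $P$ and $Q$. So $h(x)$ is congruent modulo $t$ to the ratio of the leading coefficients of $P$ and $Q$, which does not depend on $x$.

It remains to count the other $x$. Let $\tau_y$ be the greatest depth of a disc containing $y$. Then $y$ is attached to at most $\max(2,2^{n-j(\tau_y)})\le2+\int_{\tau_y<\tau<n-1}2^{n-j(\tau)}d\tau$ roots. Under the hypotheses of (c), the last factor in \eqref{E:slack} is at least $2^{n-j-2}$. So the number of $x$ to which some $y$ is attached is at most
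\[
2a+\int_{-\infty}^{n-1}2^{n-j(\tau)}(a-a(\tau))\,d\tau\le2a+4\psi,
\]
by \eqref{E:master}. Each cusp corresponds to two roots $x$.

(d) Here $M-2a>0$, so \eqref{E:master} forces $L=0$. It also forces $W(\tau)=2p$ for $\tau$ just below $n-1$, and hence for $\tau=n-1$. So $P$ has one root in each of the $2p$ discs of depth $n-1$ with $\rho(B)=2$, and no other root. By \eqref{E:adjacent}, the polynomial $\Psi=(f^n(z)-z)/\Phi_n$ has one root in each of the remaining $2N'$ discs of that depth. Thus $P\Psi$ has exactly one root for each initial segment of length $n-1$. By \eqref{E:distance}, for every word $s$,
\[
\|(P\Psi)(x_s)\|\le2^{n-1}-\sum_{j=1}^{n-1}2^{n-1-j}=1.
\]
So $P\Psi$ is a section of $\OO_C(1)$. It is a linear form because $C$ is a complete intersection. The same holds for $Q\Psi$.
\end{proof}

\subsection{Functions with many cusps in one fiber}

\begin{lemma}\label{L:fiber}
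If $n\ge10$, then no fiber of $h$ contains more than $\gamma-(2^{n-2}-\delta)/4$ cusps.
\end{lemma}

\begin{proof}
Suppose otherwise. We may assume that the fiber is the one above $\infty$. Work on the generic surface in $\PP^n$. By \eqref{E:Chern}, the bundle $F_1(h)$ satisfies $4c_2<2^{n-2}-\delta=(X-H)^2$. Proposition~\ref{P:Bog} gives $D=eH-\sum a_mX_m$ and sections $P$ of $\OO(D+H)$ and $Q$ of $\OO(D)$, not both zero, with $P=hwQ$ on $X$. Lemma~\ref{L:lattice}(a), applied to $X-H-2D$, shows that $e\le0$. By Lemma~\ref{L:lattice}(c), and because $X$ spans $\PP^n$, the section $Q$ is a nonzero constant and $P$ is a linear form.

So $h=\alpha+\sum\alpha_iz_i/w$, and $\gamma$ is the number of cusps of $X$ with $\sum\alpha_is_i\ne0$. Unless $\sum\alpha_iz_i$ is proportional to some $z_i\pm z_j$, it vanishes on at most $3/8$ of all words. This is clear if at most two $\alpha_i$ are nonzero. If $l\ge3$ of them are nonzero, it follows from Erd\H os's bound $2^{-l}\binom l{\lfloor l/2\rfloor}$ on the proportion \cite{Erdos}, applied after a general real-linear projection $\C\to\mathbb R$. In this case $\gamma\ge p+2^{n-4}\ge\Gamma_n$.

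For $z_i\pm z_j$, the degree $\gamma$ is $p$ plus the number of cusps not on $X$ where the form vanishes. If $r\nmid j-i$, the words of period dividing $r$ supply $2^{r-2}\ge\eta$ such cusps. If $r\mid j-i$, the number is $\eta$ or $N'-\eta\ge\eta$, by Proposition~\ref{P:upper}. In every case $\gamma\ge\Gamma_n$, contrary to our assumption.
\end{proof}

\subsection{Functions with few flat edges}

\begin{lemma}\label{L:edges}
If $n\ge10$ is not a prime power, then some direction has more than $\xi$ flat edges.
\end{lemma}

\begin{proof}
We may assume that the polar divisor $E$ of $h$ avoids the cusps. For a set $A$ of cusps of $X$, let $U_j(A)\subseteq H^0(A,\OO(j))$ consist of the restrictions of all $P+hQ$, where $P$ and $Q$ are forms of degree $j$. Put
\[
\Sigma_h(A)=\sum_{j\ge0}\codim U_j(A),\qquad I(A)=\Sigma(\#A)-\Sigma_h(A).
\]
Let $A_0$ be the set of all cusps of $X$. As in Castelnuovo's genus bound,
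\[
h^0(jH+E)-h^0((j-1)H+E)\ge\dim U_j(A_0).
\]
Summing over $j$ and applying Riemann--Roch gives $\Sigma_h(A_0)\ge g-1+N-\gamma$. That is,
\begin{equation}\label{E:Castelnuovo}
I(A_0)\le p+\xi.
\end{equation}

Split a set $A$ into the parts $A_\pm$ on which $z_i=\pm z_{i'}$. The kernel of the surjection $U_j(A)\to U_j(A_+)$ contains $(z_i-z_{i'})U_{j-1}(A)\simeq U_{j-1}(A_-)$. Hence $\Sigma_h(A)\le\Sigma_h(A_+)+\Sigma_h(A_-)+\#A_-$, and the same holds with the signs exchanged. By \eqref{E:Graham},
\[
I(A)\ge I(A_+)+I(A_-).
\]
The function $I$ is $0$ on a single cusp and on a flat edge, and it is $1$ on any other edge. By repeated splitting, $I(A)$ is at least the number of non-flat edges in direction $0$ contained in $A$.

Let $J=\{0,1,2,r,r+1\}$. Partition the cusps of $C$ into $2^{n-6}$ \emph{blocks} of size $32$ according to the value of $(s_i)_{i\notin J}$ up to sign. Call a block \emph{good} if it lies on $X$ and contains no flat edge with direction in $J$. We claim that a good block $A$ has $I(A)\ge17$.

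Identify $A$ with $\{\pm1\}^J$, so that forms of degree $j$ restrict to polynomials of degree at most $j$ in the $s_i$ for $i\in J$. For each $i\in J$, the $16$ squarefree monomials not involving $s_i$ and their products with $h$ are linearly independent on $A$, because no edge in direction $i$ is flat. So $\Sigma_h(A)\le30+22+10+2=64$, while $\Sigma(32)=80$. If the claim fails, then $\dim U_1(A)=10$. In that case there are two independent relations $P+hQ=0$ and $P'+hQ'=0$ on $A$, with $P,Q,P',Q'$ of degree at most $1$. The polynomial $PQ'-P'Q$ vanishes on $A$, so it equals $\sum_{i\in J}\alpha_i(s_i^2-1)$ for some constants $\alpha_i$. No nontrivial combination of the two relations omits $s_i$, so every $\alpha_i$ is nonzero. But the quadratic part of $PQ'-P'Q$ has rank at most $4$. This proves the claim.

Suppose now that each direction has at most $\xi$ flat edges. The cusps not on $X$ meet at most $b$ blocks, with $b$ as in Lemma~\ref{L:numbers}: for even $n$, the $2^{r-1}$ cusps of period dividing $r$ occupy only $2^{r-3}$ blocks. So there are at least $2^{n-6}-b-5\xi>2\xi$ good blocks. Splitting $A_0$ along the blocks gives $I(A_0)>(p-\xi)+2\xi$, contradicting \eqref{E:Castelnuovo}.
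\end{proof}

\subsection{Gonality of the periodic curves}

\begin{proof}[Proof of Theorem~\ref{T:main}(a) for $d=2$ and $n\ge3$]
By Proposition~\ref{P:upper}, it suffices to show that $h$ cannot exist. By \eqref{E:doubling}, some $a_i$ is at least $M/3\ge p$. So \eqref{E:D1} and Proposition~\ref{P:tree}(a) give $\xi\ge0$. By Lemma~\ref{L:numbers}, $n$ is not a prime power, and
\begin{equation}\label{E:room}
2p-2^{n-2}>6\xi.
\end{equation}
Call $i$ \emph{long} if $a_i\ge2p-2\xi$, and \emph{short} if $a_i\le2^{n-2}+2\xi$. By \eqref{E:D2} and Proposition~\ref{P:tree}(a), every $i$ is long or short. Some $i$ is long, since $M/3>2^{n-2}+2\xi$ by \eqref{E:room}.

If $n=6$, then $\xi=0$. For long $i$, \eqref{E:D1} and Proposition~\ref{P:tree}(a) force $a_i=2p$ and $\psi=0$. Then Proposition~\ref{P:tree}(d) contradicts Lemma~\ref{L:six}. So $n\ge10$.

\emph{Case I: every $i$ is long.}
By \eqref{E:D1}, \eqref{E:D2} and \eqref{E:room}, we have $\Delta(M,a_i)\ge2p+\max(2p-a_i,0)$ for every $i$. By Proposition~\ref{P:tree}(b), each direction has at most $\xi$ flat edges. This contradicts Lemma~\ref{L:edges}.

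\emph{Case II: some $i$ is short.}
Choose a short $i$ such that $i-1$ is long. Then $2a_i\ge2p-2\xi$ by \eqref{E:doubling}, so $\psi\le4\xi$ by \eqref{E:D1}. The hypotheses of Proposition~\ref{P:tree}(c) hold by \eqref{E:room}. So some fiber of $h$ contains at least
\[
N-(2^{n-2}+2\xi)-8\xi=p-10\xi=\gamma+\epsilon-11\xi
\]
cusps. Here $\epsilon\ge0$: in the proof of Proposition~\ref{P:tree} we found that $\Sigma(M)-2\epsilon=\sum_{\{x,x'\}}\|x-x'\|$, and by \eqref{E:distance} this sum is at most $\binom M2-\sum_{j\ge1}\beta_j(M)=\Sigma(M)$. Since $44\xi<2^{n-2}-\delta$, we have contradicted Lemma~\ref{L:fiber}.
\end{proof}

\section{Gonality of the preperiodic curves}\label{S:towers}

By Lemma~\ref{L:model}, $X_1(1)$ is a line and $X_1(2)$ is a smooth plane curve of degree $d-1$. By Noether's theorem, a smooth plane curve of degree $e\ge2$ has gonality $e-1$, attained by projection from any of its points. Projecting from a cusp, which is defined over $\Q(\mu_d)$, completes the proof of Theorem~\ref{T:main}(a).

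\begin{lemma}\label{L:cyclic}
Let $\mathcal L$ be a line bundle of degree $l>0$ on a smooth projective curve $Z$. Let $Z'\to Z$ be the cover of degree $d$ obtained by extracting a $d$th root of a section of $\mathcal L^d$ with simple zeros. Then every $h\in\C(Z')-\C(Z)$ has degree at least $(d-1)l$.
\end{lemma}

\begin{proof}
The smooth curve $Z'$ lies on the ruled surface compactifying the total space of $\mathcal L$. Its numerical class is $dZ_0$, where $Z_0$ is the zero section, and $Z_0^2=l$. By linear algebra over $\C(Z)$, the function $h$ is the restriction of a rational function on the surface whose degree $a$ on a general fiber $F$ satisfies $1\le a\le d/2$. This function defines a pencil without fixed components, of numerical class $D=aZ_0+bF$. Intersecting with the section at infinity shows that $b\ge0$. The base scheme of the pencil has length $D^2$, so
\[
\deg h\ge D\cdot Z'-D^2=a(d-a)l+(d-2a)b\ge(d-1)l.\qedhere
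\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(b)]
Fix $n\ge1$ and $\zeta$. Let $Z_m=X_1(m,n)^\zeta$, $\gamma_m=\gamma(Z_m)$ and $N=N_n$. Then $Z_1\simeq X_1(n)$. For $m\ge2$, the map $(z,c)\mapsto(f(z),c)$ exhibits $Z_m$ as the cover of $Z_{m-1}$ obtained by extracting a $d$th root of $z-c$. By induction, $Z_m$ has $d^{m-1}N$ points above $c=\infty$, and at each of them $z$ and $c$ have poles of orders $1$ and $d$.

On $Z_{m-1}$, the function $z-c$ is therefore a section of $\mathcal L^d$, where $\mathcal L$ is given by the poles of $z$ and has degree $d^{m-2}N$. Its $d^{m-1}N$ zeros are simple, because $\Phi_n(\zeta^{-1}f^{m-1}(0),c)$ has $d^{m-1}N$ distinct roots \cite[Lemma~3.3]{DP}. Lemma~\ref{L:cyclic} now gives
\begin{equation}\label{E:tower}
\min\bigl(d\gamma_{m-1},\,(d-1)d^{m-2}N\bigr)\le\gamma_m\le d\gamma_{m-1}.
\end{equation}

If $n\ge3$, then $d\gamma_1\le(d-1)N$ by \eqref{E:Gamma}. The same holds if $n=2$ and $d\ge3$, since $d(d-2)\le(d-1)^2$. In these cases \eqref{E:tower} gives $\gamma_m=d^{m-1}\gamma_1$ by induction.

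If $n=1$ or $n=d=2$, then $N=1$, and $Z_2$ is a smooth plane curve of degree $d$ whose points at infinity are defined over $\Q(\mu_d)$. So $\gamma_2=d-1$, and \eqref{E:tower} gives $\gamma_m=(d-1)d^{m-2}$ for all $m\ge2$.
\end{proof}

\end{document}
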